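\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\def\ddhash{{dd^\#}}
\def\w{\wedge}
\def\R{{\mathbb R}}
\def\A{{\mathcal A}}
\def\X{{\mathcal X}}
\def\bK{{\mathbf K}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[]{Monotone valuations and the Brunn-Minkowski theory.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\theta$ be any nonnegative, monotone and translation invariant valuation on convex bodies. We prove the Brunn-Minkowski and Alexandrov-Fenchel inequalities, and Minkowski's existence and uniqueness theorem, for the functional volume minus $\theta$. They hold on the bodies where this functional is positive and cannot be increased by passing to a smaller body. The main tool is a Monge-Amp\`ere equation twisted by the supercurrent of $\theta$.
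\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Lagerberg's superforms and supercurrents, \cite{Lagerberg}, allow one to imitate K\"ahler geometry on $\R^n$. In \cite{Berndtsson}, Berndtsson used them to treat the classical theorems on mixed volumes. He also described all monotone translation invariant valuations on convex bodies. They are the functions
$$
\theta(K)=\int e^{\omega_K}\w\Omega,\qquad \omega_K=\ddhash h_K,
$$
where $h_K$ is the support function and $\Omega$ is a weakly positive and strongly homogeneous current. Mixed volumes arise when $\Omega$ is a product of $(1,1)$-currents, and one would like to know how much of the Brunn-Minkowski theory holds without this product structure.

The valuation $\theta$ itself need not satisfy any Brunn-Minkowski inequality. The sum of the areas of the projections to two orthogonal planes in $\R^4$ equals $1$ on a unit square in either plane, and $1/2$ on the Minkowski average of the two squares. The purpose of this paper is to show that the theory does hold, for every monotone $\theta\geq0$, if it is applied instead to
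$$
P(K):=|K|-\theta(K),
$$
where $|K|$ is the volume. Put
$$
|K|_\theta:=\max\{P(L);\ L\subseteq K,\ L \text{ a convex body}\},
$$
and call $L$ \emph{stable} if $P(L)=|L|_\theta>0$. There are three main results. None of them requires smoothness or homogeneity, and for $\theta=0$ they are the classical theorems.

The first (Theorem \ref{BM}) is the Brunn-Minkowski inequality
\be\label{introBM}
|(1-t)K_0+tK_1|_\theta^{1/n}\geq(1-t)|K_0|_\theta^{1/n}+t|K_1|_\theta^{1/n},
\ee
valid whenever $|K_0|_\theta$ and $|K_1|_\theta$ are positive. We also show that a positive maximum $|K|_\theta$ is attained by only one body, and that the stable bodies form a convex set on which $\log P$ is strictly concave modulo translation.

The second (Theorem \ref{AF}) concerns the mixed derivatives $P_L(K_1,\dots,K_j)$ of $P$ at a stable body. They satisfy the Alexandrov-Fenchel inequalities
$$
P_L(K,M,K_1,\dots,K_m)^2\geq P_L(K,K,K_1,\dots,K_m)\,P_L(M,M,K_1,\dots,K_m),
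$$
as well as the corresponding inequalities between derivatives of consecutive orders, with the same constants as for the volume.

The third (Theorem \ref{Minkowski}) is Minkowski's theorem. The first variation of $\log P$ is a bijection from stable bodies, modulo translation, to the positive measures on the sphere that have barycenter zero and are not carried by a hyperplane.

The passage to subbodies in (\ref{introBM}) cannot be avoided. Guided by Bergstr\"om's inequality for determinants, Dembo, Cover and Thomas, \cite{DCT}, asked if the ratio of volume to surface area is superadditive under Minkowski addition, and V. Milman asked the same for other quotients of quermassintegrals. Fradelizi, Giannopoulos and Meyer, \cite{FGM}, showed that the answer to the first question is no when $n\geq3$. Thus the set $\{P>0\}$ is in general not even convex. Corollary \ref{ratio} shows how the inequality is repaired by taking subbodies, with any homogeneous monotone valuation in the place of surface area.

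After a summary of the formalism in Section \ref{recap}, we study the pointwise version of $P$ in Section \ref{pointwise}. In Section \ref{equation} we turn to the equation
\be\label{introeq}
e^{\ddhash\phi}\w(1-\Omega\star\chi)=c\chi
\ee
for a convex function $\phi$ on $\R^n$, where $\chi$ is a fixed probability density. The central observation is that the single inequality $P(K)>0$ produces a subsolution with gradient in $K$. Its gradient image may be smaller than $K$, and this is how subbodies enter. Section \ref{sectionBM} deduces (\ref{introBM}) and identifies the stable bodies as the gradient images of solutions to (\ref{introeq}). Section \ref{smooth} characterizes smooth stable bodies by their curvature. The last two sections contain the Alexandrov-Fenchel inequalities and Minkowski's theorem.

Several ingredients have been used before. The idea of proving inequalities for convex bodies by prescribing Monge-Amp\`ere measures is due to Gromov, \cite{Gromov}; see also \cite{ADM}. Equation (\ref{introeq}) is a real form of the equation of Fang and Ma, \cite{FM1}, which includes the $J$-equation. On compact K\"ahler manifolds, with smooth and uniformly positive data, its solvability is decided by a numerical condition of the type proposed in \cite{LS}; see \cite{CS} and \cite{FM1}. The use of subbodies is parallel to the minimal slopes of \cite{DMS} and \cite{Liu}, and Collins, \cite{Collins}, has derived Khovanskii-Teissier inequalities from concave elliptic equations. Our pointwise lemmas are closely related to results in \cite{FM1} and \cite{FM2}. In Section \ref{sectionAF} we adapt the Bochner argument of Shenfeld and van Handel, \cite{SvH}. When $\theta$ is a multiple of surface area, the maximization of $P$ belongs to the theory of Cheeger sets. The uniqueness of the maximizer and the curvature criterion then go back to \cite{Giusti} and \cite{ACC}.

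As far as we know, the three main theorems are new, and so are Theorems \ref{core}, \ref{stable} and \ref{criterion} in this generality. So is the fixed point argument in Proposition \ref{existence}, which replaces all a priori estimates and lets us treat arbitrary convex bodies and valuations.

\section{Brief recap of superforms and monotone valuations.}\label{recap}

We follow the notation of \cite{Berndtsson} and assume $n\geq2$. A convex body is a nonempty compact convex set, and $B$ is the unit ball. A body is called \emph{smooth} if its support function is smooth outside the origin, with Hessian at $x$ positive definite on $x^\perp$. A convex function $\phi$ of linear growth determines a convex body $K_\phi$, the closure of its gradient image, by
$$
h_{K_\phi}(x)=\lim_{t\to\infty}\phi(tx)/t .
$$

A symmetric matrix $A=(a_{jk})$ is identified with the form $\sum a_{jk}dx_j\w d\xi_k$, so that $\ddhash\phi$ is the Hessian of $\phi$. Forms of bidegree $(n,n)$ are identified with functions. In expressions like $e^A\w\Omega$, only the component of this bidegree is retained. Thus $e^A\w1=\det A$.

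A $(k,k)$-form is \emph{elementary} if it equals $\alpha_1\w\alpha_1^\#\w\dots\w\alpha_k\w\alpha_k^\#$ for some $(1,0)$-forms $\alpha_i$, and \emph{strong} if it is a linear combination of elementary forms. It is \emph{weakly positive} if its product with each elementary form of complementary bidegree is nonnegative. These notions extend to currents, and we apply them termwise to sums of different bidegrees. If a current $\Omega$ is closed, strong and weakly positive, then $e^{\ddhash\phi}\w\Omega$ is a positive measure for every convex $\phi$. It is weakly continuous under locally uniform convergence of $\phi$ (\cite[Section 4]{Berndtsson}). For $\Omega=1$ it is the Monge-Amp\`ere measure $MA(\phi)$.

By a \emph{monotone valuation} we always mean a translation invariant valuation such that $0\leq\theta(K)\leq\theta(L)$ when $K\subseteq L$. By McMullen, \cite{McMullen}, it is continuous, and $\theta(\sum t_iK_i)$ is a polynomial of degree at most $n$ in $t_i\geq0$. Its homogeneous components are monotone by \cite[Theorem 2.12]{BF}. Applying the results of \cite[Section 15]{Berndtsson} to each of them, we get the following.

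\begin{thm}[Berndtsson]\label{representation}
Every monotone valuation can be written
$$
\theta(K)=\int e^{\omega_K}\w\Omega,\qquad \Omega=\Omega_0+\dots+\Omega_n,
$$
where $\Omega_k$ is a closed, strong and weakly positive $(k,k)$-current on $\R^n$, whose coefficients are measures homogeneous of order $-k$. If $\theta$ is smooth under the action of $GL(n,\R)$, then $\Omega$ is smooth outside the origin.
\end{thm}

Here $\Omega_0$ is a constant and $\Omega_n=\theta(\{0\})\delta_0$. The other components are extended trivially across the origin. They are closed there, since they are obtained as weak limits, with uniformly small mass near the origin, of linear combinations of products $\omega_{K_1}\w\dots\w\omega_{K_k}$.

For the rest of the paper we fix the probability density $\chi(x)=c_n\exp(-\sqrt{1+|x|^2})$ and put
$$
\tilde\Omega:=\Omega\star\chi .
$$
This form is smooth, closed, strong and weakly positive. Since $\log\chi$ is $1$-Lipschitz,
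\be\label{harnack}
0\leq e^A\w\tilde\Omega(x)\leq e^{|x-y|}\,e^A\w\tilde\Omega(y)\qquad\text{for all } A\geq0 .
\ee

\begin{lma}\label{mass}
If $\phi$ is convex and of linear growth, then
$$
\int e^{\ddhash\phi}\w\tilde\Omega=\theta(K_\phi),\qquad \int MA(\phi)=|K_\phi| .
$$
\end{lma}

\begin{proof}
We use the comparison argument of \cite[Section 5]{Berndtsson}. Let $m(\phi)=\int e^{\ddhash\phi}\w\Omega$, and suppose that $\psi$ is convex and $\psi-\phi$ tends to infinity at infinity. For large $C$, the function $\max(\phi,\psi-C)$ equals $\phi$ on a given ball, and it equals $\psi-C$ outside a compact set. Since $\Omega$ is closed, it has the same mass as $\psi$ on all large balls. Hence $m(\phi)\leq m(\psi)$.

If $K'$ lies in the interior of $K_\phi$, and $K_\phi$ lies in the interior of $K''$, comparison with $h_{K'}$ and $h_{K''}$ gives $\theta(K')\leq m(\phi)\leq\theta(K'')$. Thus $m(\phi)=\theta(K_\phi)$ when $K_\phi$ has interior points. In general we apply this to $\phi+\epsilon|x|$ and use that both sides are polynomials in $\epsilon$.

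Translating the variable does not change $K_\phi$, so the identity also holds for all translates of $\Omega$. The measure $e^{\ddhash\phi}\w\tilde\Omega$ is the $\chi$-average of the measures given by these translates. This is clear for smooth $\phi$, and follows in general by regularization and dominated convergence. The first formula follows, and the second is the case $\Omega=1$.
\end{proof}

\section{A twisted determinant.}\label{pointwise}

In this section $\Omega$ is a weakly positive form with constant coefficients on $\R^N$. For symmetric matrices $A$ we put
$$
D(A):=e^A\w(1-\Omega).
$$
When $A>0$ we write $D(A)=(1-F(A))\det A$, and we let $\Gamma=\{A>0;\ F(A)<1\}$. Note that a positive semidefinite matrix lies in $\Gamma$ if and only if $D(A)>0$.

\begin{lma}\label{concave}
\emph{(a)} The function $F$ is decreasing, and $e^\tau F(A)$ is jointly convex in $A>0$ and $\tau\in\R$. Hence $\Gamma$ is convex. If $A\in\Gamma$ and $C\geq0$ is nonzero, then $A+C\in\Gamma$ and $D(A+C)>D(A)$.

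\emph{(b)} The function $\log\big((1-e^\tau F(A))\det A\big)$ is jointly concave where $e^\tau F(A)<1$.

\emph{(c)} If $N\geq2$, then $D^{1/N}$ is concave on $\Gamma$.
\end{lma}

\begin{proof}
Given $A>0$ and a symmetric $W$, choose a basis of $(1,0)$-forms such that $A=\sum\alpha_j\w\alpha_j^\#$ and $W=\sum w_j\alpha_j\w\alpha_j^\#$. Expanding the exponential we get
\be\label{Fline}
F(A+tW)=\sum_{J\subseteq\{1,\dots,N\}}c_J\prod_{j\in J}(1+tw_j)^{-1},
\ee
where $c_J\geq0$ by weak positivity. Each product is log-convex in $t$, and it is decreasing if $W\geq0$. This gives (a), and (b) follows since $\log\det$ is concave.

For (c), put $\ell(t)=\log D(A+tW)$ with $A\in\Gamma$. We must show that $-N\ell''\geq(\ell')^2$ at $t=0$. Write $w_J=\sum_{j\in J}w_j$ and
$$
y=\frac{\sum_J c_Jw_J}{1-F(A)},\qquad z=\frac{\sum_J c_J\big(w_J^2+\sum_{j\in J}w_j^2\big)}{1-F(A)} .
$$
Let $b$ be the mean of the $w_j$. Changing the sign of $W$ if necessary, we assume $b\geq0$. Define $\rho\geq0$ by $\sum(w_j-b)^2=N\rho^2/(N-1)$. From (\ref{Fline}) we have $\ell'=Nb+y$ and $-\ell''=\sum w_j^2+z+y^2$, so
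$$
-N\ell''-(\ell')^2=\frac{N^2\rho^2}{N-1}+Nz-2Nby+(N-1)y^2 .
$$
The numbers $w_j-b$ have sum zero, so $|w_j-b|\leq\rho$ by Cauchy's inequality. Let $\sigma=\max(b-\rho,0)$. Then
$$
w_J^2+\sum_{j\in J}w_j^2\geq2\sigma w_J
$$
for all $J$. This is trivial if $\sigma=0$, and otherwise it holds because every $w_j\geq\sigma$. Thus $z\geq2\sigma y$. Since $0\leq b-\sigma\leq\rho$,
$$
-N\ell''-(\ell')^2\geq\frac{N^2\rho^2}{N-1}-2N\rho|y|+(N-1)y^2=\frac{(N\rho-(N-1)|y|)^2}{N-1}\geq0 .
$$
\end{proof}

We denote by $\partial_C$ the derivative in the direction of the matrix $C$.

\begin{lma}\label{restriction}
Let $A\in\Gamma$ and $E=dx_N\w d\xi_N$. Then $\partial_ED$ is the twisted determinant on $\{x_N=0\}$ defined by the restriction of $\Omega$, and the restriction of $A$ lies in the corresponding set $\Gamma$. Moreover, $\partial_{C_1}\cdots\partial_{C_m}D(A)>0$ if $m\leq N$ and all $C_i>0$.
\end{lma}

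\begin{proof}
We have $\partial_ED(A)=E\w e^A\w(1-\Omega)$, and the restriction of $\Omega$ is weakly positive. Since $e^{A+tE}=e^A\w(1+tE)$, the value of the restricted function $F$ is $\lim_{t\to\infty}F(A+tE)\leq F(A)<1$. The last claim follows by induction on $m$, since $C_m=\sum dx_i\w d\xi_i$ in suitable linear coordinates.
\end{proof}

\section{A twisted Monge-Amp\`ere equation.}\label{equation}

Let $\theta$ be a monotone valuation, and let $D_x$, $F_x$ and $\Gamma_x$ be the objects defined by the form $\tilde\Omega(x)$. For convex $\phi$ of linear growth we consider the signed measure
$$
M(\phi):=e^{\ddhash\phi}\w(1-\tilde\Omega).
$$
By Lemma \ref{mass}, its total mass is $P(K_\phi)$. We write $\phi''(x)$ for the Hessian in the sense of Alexandrov, which exists almost everywhere.

\begin{df}
A \emph{subsolution} is a convex function $\phi$ of linear growth such that $\phi''(x)\in\Gamma_x$ for almost every $x$.
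\end{df}

The definition ignores the singular part of the Hessian. The next lemma shows that this part always contributes with the right sign.

\begin{lma}\label{subsolution}
The absolutely continuous part of $M(\phi)$ has density $D_x(\phi''(x))$. If $\phi$ is a subsolution, then $M(\phi)\geq0$, and therefore
\be\label{key}
P(K_\phi)\geq\int D_x(\phi''(x))\,dx>0 .
\ee
\end{lma}

\begin{proof}
At a point $x$ of twice differentiability, the functions
$$
y\to r^{-2}\big(\phi(x+ry)-\phi(x)-r\,y\cdot\partial\phi(x)\big)
$$
tend locally uniformly to a quadratic form with Hessian $\phi''(x)$ as $r\to0$. Let $\kappa_r$ be a standard mollifier supported in $rB$. By the weak continuity of the currents $(\ddhash\phi)^k$ and the continuity of $\tilde\Omega$, we get $M(\phi)\star\kappa_r(x)\to D_x(\phi''(x))$. The first claim follows from Lebesgue's differentiation theorem.

Now let $\phi$ be a subsolution and $\phi_r=\phi\star\kappa_r$. The singular part of the Hessian of $\phi$ is positive semidefinite, so $\phi_r''\geq\phi''\star\kappa_r>0$. By Lemma \ref{concave}(a), Jensen's inequality and (\ref{harnack}),
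$$
F_x(\phi_r''(x))\leq\int F_x(\phi''(y))\kappa_r(x-y)\,dy\leq e^r .
$$
This says that $e^{\ddhash\phi_r}\w\tilde\Omega\leq e^rMA(\phi_r)$. Letting $r\to0$ we get $M(\phi)\geq0$.
\end{proof}

\begin{prop}\label{existence}
Suppose that $c=P(K)>0$. Then there is a convex function $\phi$ with $K_\phi\subseteq K$ and $M(\phi)\geq c\chi$. In particular $\phi$ is a subsolution, and $D_x(\phi'')\geq c\chi$ almost everywhere.
\end{prop}

\begin{proof}
Let $\X$ be the set of convex functions with $\phi(0)=0$ and $K_\phi\subseteq K$. It is convex, and it is compact under locally uniform convergence. If $\nu$ is a compactly supported positive measure of mass $|K|$, there is exactly one $\psi\in\X$ with $MA(\psi)=\nu$. Indeed, this equation says that the gradient of the Legendre transform of $\psi$ carries Lebesgue measure on $K$ to $\nu$, so the claim is the theorem of Brenier and McCann, \cite{Brenier}, \cite{McCann}.

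Fix $R>0$ and a continuous function $0\leq\eta\leq1$ of compact support, equal to $1$ on $RB$. For $\phi\in\X$ put
$$
\nu(\phi)=\eta\,\big(e^{\ddhash\phi}\w\tilde\Omega+c\chi\big).
$$
This measure and its mass depend continuously on $\phi$. The mass is positive. By Lemma \ref{mass} and the monotonicity of $\theta$, it is at most $\theta(K)+c=|K|$. Hence there are a unique number $\lambda\geq1$ and a unique $\psi\in\X$ such that
$$
MA(\psi)=\lambda\,\nu(\phi).
$$
The map $\phi\to\psi$ is continuous, by uniqueness, the compactness of $\X$ and the continuity of $MA$. By the Schauder-Tychonoff theorem it has a fixed point $\phi_R$. Since $\lambda\geq1$, we have $M(\phi_R)\geq c\chi$ in the interior of $RB$. Any limit point of $\phi_R$ as $R\to\infty$ satisfies this inequality on $\R^n$. The last statement follows from Lemma \ref{subsolution}.
\end{proof}

\section{The Brunn-Minkowski inequality.}\label{sectionBM}

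The maximum defining $|K|_\theta$ exists by Blaschke's selection theorem. We can now prove the first main result.

\begin{thm}\label{BM}
Let $\theta$ be a monotone valuation, and suppose that $|K_0|_\theta>0$ and $|K_1|_\theta>0$. Then $K_t=(1-t)K_0+tK_1$ satisfies
$$
|K_t|_\theta\geq\Big((1-t)|K_0|_\theta^{1/n}+t|K_1|_\theta^{1/n}\Big)^n,\qquad 0\leq t\leq1 .
$$
Moreover, the set of pairs $(K,\tau)$ with $|K|_{e^\tau\theta}>0$ is convex, and $\log|K|_{e^\tau\theta}$ is concave on it.
\end{thm}

\begin{proof}
Put $c_i=|K_i|_\theta$. Proposition \ref{existence}, applied to a maximizing body in $K_i$, gives a subsolution $\phi_i$ with $K_{\phi_i}\subseteq K_i$ and $D_x(\phi_i'')\geq c_i\chi$. Let $\phi_t=(1-t)\phi_0+t\phi_1$. Then $K_{\phi_t}\subseteq K_t$. By Lemma \ref{concave}, $\phi_t$ is a subsolution and
$$
D_x(\phi_t'')\geq\big((1-t)c_0^{1/n}+tc_1^{1/n}\big)^n\chi .
$$
The inequality now follows from (\ref{key}). For the second statement we choose $\phi_i$ for the valuation $e^{\tau_i}\theta$ and use part (b) of the lemma instead of (c).
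\end{proof}

We need one more way of combining two subsolutions $\phi_0$ and $\phi_1$. The convex function
\be\label{softmax}
\Phi=\log(e^{\phi_0}+e^{\phi_1})
\ee
has $K_\Phi=\operatorname{conv}(K_{\phi_0}\cup K_{\phi_1})$. With $s=e^{\phi_0-\Phi}$ and $v=\partial\phi_0-\partial\phi_1$, its Hessian is almost everywhere
$$
\Phi''=s\phi_0''+(1-s)\phi_1''+s(1-s)\,v\otimes v .
$$
By Lemma \ref{concave}, $\Phi$ is a subsolution and
\be\label{softmaxineq}
D_x(\Phi'')\geq D_x(\phi_0'')^sD_x(\phi_1'')^{1-s},
\ee
with strict inequality where $v\neq0$.

\begin{thm}\label{core}
If $|K|_\theta>0$, there is exactly one convex body $L\subseteq K$ with $P(L)=|K|_\theta$.
\end{thm}

We call this body the \emph{core} of $K$. It is clearly stable.

\begin{proof}
Let $c=|K|_\theta$ and let $L$ be a maximizer. Near $\tau=0$, the concave function $\log|K|_{e^\tau\theta}$ lies above the smooth function $\log(|L|-e^\tau\theta(L))$, and they agree at $0$. It is therefore differentiable at $0$, and
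\be\label{derivative}
\frac{d}{d\tau}\Big|_{\tau=0}\log|K|_{e^\tau\theta}=-\frac{\theta(L)}{c}.
\ee
Hence all maximizers have the same value of $\theta$, and so the same positive volume. In particular, no maximizer is properly contained in another.

Apply Proposition \ref{existence} to $L$. By (\ref{key}), the body $K_\phi\subseteq L$ is a maximizer, so $K_\phi=L$. If $L_0$ and $L_1$ are maximizers, then (\ref{softmaxineq}) and (\ref{key}) show that $\operatorname{conv}(L_0\cup L_1)$ is one too. It must then equal both $L_0$ and $L_1$.
\end{proof}

\begin{thm}\label{stable}
For a convex body $L$ the following are equivalent.

\emph{(i)} $L$ is stable.

\emph{(ii)} For some $c>0$, the equation $M(\phi)=c\chi$ has a convex solution with $K_\phi=L$.

\emph{(iii)} There is a subsolution with $K_\phi=L$.

\noindent In this case $c=P(L)$, and the solution is unique up to an additive constant.
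\end{thm}

\begin{proof}
If $L$ is stable, the previous proof gives $\phi$ with $K_\phi=L$ and $M(\phi)\geq P(L)\chi$. Both sides have mass $P(L)$, so they are equal. Thus (i) implies (ii), and (ii) implies (iii) by Lemma \ref{subsolution}.

Assume (iii). Then $P(L)>0$. Let $L'$ be the core of $L$ and let $\phi_0$ be the solution belonging to $L'$. We use (\ref{softmax}) with $\phi_1=\phi-C$. Then $K_\Phi=L$, and $s\to1$ pointwise as $C\to\infty$. By (\ref{key}), (\ref{softmaxineq}) and Fatou's lemma, $P(L)\geq P(L')$. So $L$ is stable.

Finally, if $\phi_0$ and $\phi_1$ are two solutions for $L$, then $D_x(\Phi'')\geq c\chi$, while the integral of $D_x(\Phi'')$ is at most $c$. Hence $v=0$ almost everywhere.
\end{proof}

\begin{cor}\label{convexset}
If $L_0$ and $L_1$ are stable, so are $L_t=(1-t)L_0+tL_1$ and $L_0+K$, for $0\leq t\leq 1$ and any convex body $K$. The function $P(L_t)^{1/n}$ is concave in $t$. For $0<t<1$,
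$$
P(L_t)\geq P(L_0)^{1-t}P(L_1)^t,
$$
with equality if and only if $L_0$ and $L_1$ are translates.
\end{cor}

\begin{proof}
The class of subsolutions is convex and is preserved by addition of $h_K$. Together with Theorems \ref{stable} and \ref{BM}, this gives everything except the case of equality.

Translates clearly give equality. Conversely, suppose that equality holds for one $t$. The concavity of $P^{1/n}$ forces $P(L_0)=P(L_1)=:c$, and then $P(L_s)=c$ for all $s$. The function $g(s,\tau)=\log|L_s|_{e^\tau\theta}$ is concave for $0\leq s\leq1$ and small $\tau$, and it is constant on the segment $\tau=0$. An affine function that supports $g$ at $(1/2,0)$ therefore supports it along the whole segment. By (\ref{derivative}), $\theta(L_s)$ is independent of $s$. Then $|L_s|$ is also constant, and the equality case of the classical Brunn-Minkowski theorem shows that $L_0$ and $L_1$ are translates.
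\end{proof}

We now return to the question of Dembo, Cover and Thomas. Let $\theta\neq0$ be monotone and homogeneous of degree $k<n$. For bodies with interior points we put
$$
R(K)=\Big(\frac{|K|}{\theta(K)}\Big)^{1/(n-k)},\qquad \hat R(K)=\sup_{L\subseteq K}R(L).
$$

\begin{cor}\label{ratio}
We have $\hat R(K_0+K_1)\geq\hat R(K_0)+\hat R(K_1)$. If $\hat R(K_i)=R(K_i)$ for $i=0,1$, then also $R(K_0+K_1)\geq R(K_0)+R(K_1)$.
\end{cor}

\begin{proof}
Both functions are homogeneous of order $1$, and $\hat R(K)>1$ means that $|K|_\theta>0$. Let $0<r_i<\hat R(K_i)$. The body $K=(K_0+K_1)/(r_0+r_1)$ is a convex combination of the bodies $K_i/r_i$, so $\hat R(K)>1$ by Theorem \ref{BM}. This proves the first claim.

For the second, take $r_i=R(K_i)$ and $0<\epsilon<1$. If $L\subseteq K_i/r_i$, then
$$
|L|-(1-\epsilon)\theta(L)\leq\epsilon\theta(L)\leq\epsilon\theta(K_i/r_i),
$$
with equality for $L=K_i/r_i$. Thus the bodies $K_i/r_i$ are stable for $(1-\epsilon)\theta$, and so is $K$. Hence $|K|>(1-\epsilon)\theta(K)$ for all $\epsilon$, which gives $R(K)\geq1$.
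\end{proof}

For surface area, the first inequality is the known Brunn-Minkowski inequality for the Cheeger constant, a limiting case of \cite{CCS}. The corollary applies equally to the other quermassintegrals, to mixed volumes, and to sums of volumes of $k$-dimensional projections.

\section{Smooth stable bodies.}\label{smooth}

Let $\theta$ be a smooth monotone valuation. For $|x|=1$, the restriction of $\Omega(x)$ to $x^\perp$ is weakly positive. It defines functions $D^x$ and $F^x$ as in Section \ref{pointwise}, with $N=n-1$. If $f$ is smooth and $1$-homogeneous, we let $f''$ denote its Hessian at $x$, restricted to $x^\perp$. By Stokes' formula (\cite[Sections 8 and 15]{Berndtsson}), the first variation of $P$ at a smooth body is
\be\label{variation}
\frac{d}{dt}\Big|_{t=0}P(h_L+tf)=\int\ddhash f\w e^{\omega_L}\w(1-\Omega)=\int_{|x|=1}f\,D^x(h_L'')\,dS .
\ee
Here we identify a body with its support function. Taking $f\leq0$, we see that a smooth stable body satisfies
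\be\label{curvature}
F^x(h_L'')\leq1\qquad\text{for all } |x|=1 .
\ee

We shall prove the converse after a regularization lemma. Say that $\theta$ is \emph{strict} if $\theta(K)=\theta'(K)+\delta|K+B|$, where $\theta'$ is smooth and monotone and $\delta>0$. Note also that if $\theta_1$ and $\theta_2$ are monotone, then a body that is stable for $\theta_1+\theta_2$ is stable for $\theta_1$.

\begin{lma}\label{regularization}
Let $L$ be stable for a monotone valuation $\theta$.

\emph{(a)} If $\theta$ is strict and $0<\epsilon<1$, then $L$ is a limit of smooth bodies that are stable for $(1-\epsilon)\theta$.

\emph{(b)} In general there are smooth monotone valuations $\theta_j\to\theta$ and smooth bodies $L_j\to L$, such that $L_j$ is stable for $\theta_j$ and satisfies (\ref{curvature}) for $\theta_j$ with strict inequality. The convergence of $\theta_j$ is uniform on bounded families of bodies.
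\end{lma}

\begin{proof}
(a) For $g\in SO(n)$, the body $gL$ is stable for $\theta\circ g^{-1}$. We have
$$
\theta\circ g^{-1}-(1-\epsilon)\theta=(\theta'\circ g^{-1}-\theta')+\epsilon\theta'+\epsilon\delta\,|\cdot+B| .
$$
The form of the first term on the right tends to zero uniformly on the sphere as $g$ tends to the identity. The form of $|\cdot+B|$ is $e^{\omega_B}$, and its restriction to $x^\perp$ lies in the interior of the weakly positive cone. For $g$ near the identity, the form of the sum thus has weakly positive restrictions. By the first variation formula, applied along segments between smooth bodies, the sum is increasing. It is also nonnegative on points. Hence $gL$ is stable for $(1-\epsilon)\theta$.

Take the Minkowski average of $gL$ with respect to a smooth probability density on $SO(n)$, supported near the identity. It is a limit of finite averages, so it is stable for $(1-\epsilon)\theta$ by Corollary \ref{convexset}. Its support function is smooth outside the origin. Adding a small ball, we get a smooth stable body as close to $L$ as we like.

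(b) Convolution with an approximate identity on $GL(n,\R)$, and addition of $|\cdot+B|/j$, give strict valuations $\theta^j\to\theta$. For large $j$, $L$ has a core with respect to $\theta^j$. Every limit point of these cores maximizes $P$ among the subbodies of $L$, so they converge to $L$ by Theorem \ref{core}. By (a) we can approximate them by smooth bodies $L_j$ that are stable for $(1-1/j)\theta^j$. Then $\theta_j=(1-2/j)\theta^j$ has the required properties.
\end{proof}

\begin{thm}\label{criterion}
Let $\theta$ be a smooth monotone valuation. A smooth body $L$ is stable if and only if $P(L)>0$ and (\ref{curvature}) holds.
\end{thm}

\begin{proof}
Only sufficiency remains. The hypotheses persist for $(1-\epsilon)\theta+\delta|\cdot+B|$ if $\delta$ is small compared to $\epsilon$, and the maximizing property passes to the limit. We may therefore assume that $\theta$ is strict.

Let $L'$ be the core of $L$. Choose smooth bodies $L_j'\to L'$ that are stable for $\theta_j=(1-1/j)\theta$, and numbers $\eta_j\downarrow0$ such that $L_j'\subseteq L_j:=L+\eta_jB$. Both $L_j'$ and $L_j$ satisfy (\ref{curvature}) for $\theta_j$. Since $F^x$ is convex, so do all bodies on the segment between them. Formula (\ref{variation}), with $f=h_{L_j}-h_{L_j'}\geq0$, gives
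$$
|L_j|-\theta_j(L_j)\geq|L_j'|-\theta_j(L_j').
$$
In the limit $P(L)\geq P(L')$.
\end{proof}

\begin{remark}
Let $\theta(K)$ be the coefficient of $t^q$ in $|K+tB|$, where $1\leq q\leq n-1$. Then $\Omega=\omega_B^q/q!$, and $F^x(h_K'')$ is the elementary symmetric function $\sigma_q$ of the principal curvatures. Apply the theorem to $s\theta$ with $s<|K|/\theta(K)$. We find that a smooth body satisfies $\hat R(K)=R(K)$ precisely when $\max\sigma_q\leq\theta(K)/|K|$. The second inequality in Corollary \ref{ratio} thus holds under an explicit curvature bound.
\end{remark}

\section{The Alexandrov-Fenchel inequalities.}\label{sectionAF}

For a convex body $L$ we put
$$
P_L(K_1,\dots,K_j)=\frac{\partial^j}{\partial t_1\cdots\partial t_j}\Big|_{t=0}P(L+t_1K_1+\dots+t_jK_j),
$$
which means $P(L)$ when $j=0$. This is symmetric and Minkowski linear in each $K_i$, so it extends to differences of support functions. When $\theta=0$ it equals $\frac{n!}{(n-j)!}V(K_1,\dots,K_j,L[n-j])$.

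\begin{thm}\label{AF}
Let $\theta$ be a monotone valuation and $L$ a stable body. Then all $P_L(K_1,\dots,K_j)$ are nonnegative. Let $0\leq m\leq n-2$, and let $\bK=(K_1,\dots,K_m)$ be convex bodies. For all convex bodies $K$ and $M$,
\be\label{AF1}
P_L(K,M,\bK)^2\geq P_L(K,K,\bK)\,P_L(M,M,\bK).
\ee
For every difference $f$ of support functions,
\be\label{AF2}
P_L(\bK)\,P_L(f,f,\bK)\leq\frac{n-m-1}{n-m}\,P_L(f,\bK)^2 .
\ee
\end{thm}

The case $m=0$ will come from the Brunn-Minkowski inequality. For $m>0$ we use a variant of the argument in \cite{SvH}, with an extra term of rank one because $P$ is not homogeneous. We need it twice, so we state it separately.

Let $X$ be a finite set with counting measure, or a connected sphere with surface measure. All functions on $X$ are assumed smooth. Let $r_0$ be a function, $f\to r_1(f)$ a linear map and $(f,g)\to r_2(f,g)$ a symmetric bilinear map, both with values in functions. We assume that $\int f\,r_1(g)$ and $\int f\,r_2(g,h)$ are symmetric in all their arguments. A linear operator will be called \emph{elliptic} if it is a matrix with positive entries off the diagonal, or a second order differential operator with positive definite leading coefficient.

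\begin{lma}\label{Bochner}
Suppose that $h$, $r_0$, $r_1(h)$ and $r_2(h,h)$ are positive, and that $f\to r_2(f,h)$ is elliptic. Suppose also that $\gamma>0$ and
$$
r_0\,r_2(f,f)\leq\gamma\,r_1(f)^2
$$
pointwise, for all $f$. Then, for all $f$,
$$
\int h\,r_0\int h\,r_2(f,f)\leq\gamma\Big(\int h\,r_1(f)\Big)^2 .
$$
\end{lma}

\begin{proof}
Put $\rho=r_2(h,h)/h$ and
$$
\eta(f)=-\gamma\,\frac{\int f\,r_1(h)}{\int h\,r_0},\qquad \A f=r_2(f,h)+\eta(f)\,r_1(h).
$$
The operator $\A$ is symmetric, and the claim is that $\int f\A f\leq0$. If this fails, the largest eigenvalue $\lambda$ of the problem $\A f=\lambda\rho f$ is positive. Let $f$ be a corresponding eigenfunction with $\int\rho f^2=1$.

At each point of $X$, consider the quadratic form
$$
q(g,s)=r_2(g,g)+2s\,r_1(g)+s^2r_0/\gamma,\qquad s\in\R .
$$
By hypothesis it is the sum of a square and a negative semidefinite form, and $q(h,0)>0$. The reverse Cauchy inequality for the pairs $(f,\eta(f))$ and $(h,0)$ gives
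$$
(\A f)^2\geq q(f,\eta(f))\,r_2(h,h).
$$
We divide by $\rho$ and integrate. By symmetry and the choice of $\eta(f)$,
$$
\lambda^2\geq\int h\,q(f,\eta(f))=\int f\,r_2(f,h)+\eta(f)\int f\,r_1(h)=\int f\A f=\lambda .
$$
Hence $\lambda\geq1$.

On the other hand, write $f=uh$. If $a$ denotes the matrix, or the leading coefficient, of the symmetric operator $r_2(\cdot,h)$, then $\int\rho f^2-\int f\,r_2(f,h)$ equals
$$
\frac12\sum a_{ij}h_ih_j(u_i-u_j)^2\qquad\text{or}\qquad\int h^2a(du,du),
$$
respectively. Thus $\int f\,r_2(f,h)\leq1$, with equality only if $u$ is constant. The term $\eta(f)\int f\,r_1(h)$ is nonpositive, and it is negative if $u$ is constant. Hence $\lambda<1$, a contradiction.
\end{proof}

The first application is a twisted version of Alexandrov's inequality for mixed discriminants.

\begin{prop}\label{discriminant}
In the setting of Section \ref{pointwise}, let $A\in\Gamma$ and $C_1,\dots,C_m>0$, where $d=N-m\geq2$. Put $G=\partial_{C_1}\cdots\partial_{C_m}D$. Then, for every symmetric $W$,
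$$
G(A)\,\partial_W^2G(A)\leq\frac{d-1}{d}\,\big(\partial_WG(A)\big)^2 .
$$
\end{prop}

\begin{proof}
We fix $d$ and use induction on $m$. The case $m=0$ is Lemma \ref{concave}(c). If $m>0$, choose linear coordinates in which $C_m$ is the identity and $W$ is diagonal. We regard diagonal matrices as functions on $X=\{1,\dots,N\}$, and take $h=C_m$. With $E_i=dx_i\w d\xi_i$, put
$$
G_i=\partial_{E_i}\partial_{C_1}\cdots\partial_{C_{m-1}}D ,
$$
and let $r_0$, $r_1(f)$ and $r_2(f,g)$ have the values $G_i(A)$, $\partial_fG_i(A)$ and $\partial_f\partial_gG_i(A)$ at $i$. The symmetry conditions hold because derivatives commute. Positivity and ellipticity follow from Lemma \ref{restriction}. By the same lemma, $\partial_{E_i}D$ is a twisted determinant in dimension $N-1$, so the induction hypothesis gives the pointwise inequality with $\gamma=(d-1)/d$. The conclusion of Lemma \ref{Bochner} for $f=W$ is the claim.
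\end{proof}

\begin{proof}[Proof of Theorem \ref{AF}]
All quantities in the theorem are coefficients of polynomials of bounded degree, so they depend continuously on $\theta$ and on the bodies. By Lemma \ref{regularization}(b), we may assume that $\theta$, $f$ and all bodies are smooth, and that (\ref{curvature}) holds strictly. After translation, all $h_{K_i}$ are positive on the sphere. Differentiating (\ref{variation}) we get, for $1\leq j\leq n$,
\be\label{mixed}
P_L(f_1,\dots,f_j)=\int_{|x|=1}f_j\;\partial_{f_1''}\cdots\partial_{f_{j-1}''}D^x(h_L'')\,dS .
\ee
In particular $P_L(K_1,\dots,K_j)>0$, by Lemma \ref{restriction}.

We prove (\ref{AF2}) first. Let $m=0$. By Theorem \ref{criterion}, $h_L+tf$ is the support function of a stable body for small $|t|$. Thus $P(h_L+tf)^{1/n}$ is concave, which is (\ref{AF2}).

Let $m>0$. Take $X=S^{n-1}$, $h=h_{K_m}$ and $C_i=h_{K_i}''$. With $G^x=\partial_{C_1}\cdots\partial_{C_{m-1}}D^x$, define
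$$
r_0=G^x(h_L''),\qquad r_1(f)=\partial_{f''}G^x(h_L''),\qquad r_2(f,g)=\partial_{f''}\partial_{g''}G^x(h_L'').
$$
The symmetry conditions follow from (\ref{mixed}). Positivity follows from Lemma \ref{restriction}. So does ellipticity, since the leading coefficient of $r_2(\cdot,h)$ is given by derivatives in directions of rank one. Proposition \ref{discriminant}, in dimension $n-1$ and with $m-1$ derivatives, gives the pointwise inequality with $\gamma=(n-m-1)/(n-m)$. By (\ref{mixed}), the conclusion of Lemma \ref{Bochner} is (\ref{AF2}).

Since $P_L(\bK)>0$, (\ref{AF2}) shows that the quadratic form $P_L(f,f,\bK)$ is negative semidefinite on the hyperplane $P_L(f,\bK)=0$. The reverse Cauchy inequality then gives (\ref{AF1}).
\end{proof}

\begin{remark}
The inequalities (\ref{AF2}) say that the homogeneous polynomial
$$
y^nP\Big(L+\sum_i (t_i/y)K_i\Big)
$$
is Lorentzian in the sense of Br\"and\'en and Huh, \cite{BH}. As an example, let $L$ be the unit cube and let $K_i$ be its edges through the origin. Let $\theta(K)=\sum_Jc_J|\pi_JK|$, where $\pi_J$ forgets the coordinates in $J$, $c_J\geq0$ and $\sum c_J<1$. The cube is stable, since $|\pi_JK|\geq|K|$ for its subbodies. The coefficient of $y^{n-|I|}\prod_{i\in I}t_i$ is $1-\sum_{J\cap I=\emptyset}c_J$. In this way we recover the complete log-concavity of coverage functions, proved by Abdolazimi and Oveis Gharan, \cite{AOG}.
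\end{remark}

\begin{remark}
If $\theta(K)=nV(K[n-1],M)$ and $j<n$, then $P_L(K_1,\dots,K_j)$ is a positive multiple of
$$
V(K_1,\dots,K_j,\zeta,L[n-j-1]),\qquad \zeta=h_L-(n-j)h_M .
$$
Thus (\ref{AF1}) is an Alexandrov-Fenchel inequality in which one reference function need not be convex. When $L$ is a ball and $j\geq3$, this example is covered by a theorem of Brauner and Ortega-Moreno, \cite{BOM}.
\end{remark}

\section{Minkowski's problem.}\label{sectionMinkowski}

Let $\theta$ be a monotone valuation and $L$ a convex body. The derivative $\theta_L(K)$ of $\theta(L+tK)$ at $t=0$ extends linearly to differences of support functions. By monotonicity it is nonnegative on nonnegative functions, so it is given by a positive measure on the sphere. Subtracting this measure from the surface area measure of $L$, we get a measure $\mu_L$ such that
$$
P_L(f)=\int f\,d\mu_L .
$$
For instance, if $\theta$ is a nonnegative combination of the intrinsic volumes of degree less than $n$, then $\mu_L=S_{n-1}(L)-\sum_{j<n-1}a_jS_j(L)$, where the $S_j$ are the area measures and $a_j\geq0$.

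\begin{thm}\label{Minkowski}
Let $\theta$ be a monotone valuation such that $P$ is positive somewhere, and let $\mu$ be a finite measure on the sphere. There is a stable body $L$ with
$$
\mu_L=P(L)\,\mu
$$
if and only if $\mu$ is positive, has barycenter zero and is not carried by a hyperplane through the origin. The body $L$ is unique up to translation.
\end{thm}

\begin{proof}
Let $L$ be stable. If $K\subseteq M$, then $P(L+tK)\leq P(L+tM)$, since $L+tM$ is stable. Hence $\mu_L\geq0$. The barycenter vanishes by translation invariance. Let $I=[-u,u]$ with $u\neq0$, and let $\phi$ be the solution from Theorem \ref{stable}. Applying (\ref{key}) and Lemma \ref{concave}(a) to $\phi+\sqrt{1+(x\cdot u)^2}$, we get $P(L+I)>P(L)$. Since $P(L+tI)^{1/n}$ is concave, it follows that $\int|x\cdot u|\,d\mu_L=P_L(I)>0$. The conditions are thus necessary.

If $L_0$ and $L_1$ are two solutions, the concave function $\log P((1-t)L_0+tL_1)$ has the derivative $\int(h_{L_1}-h_{L_0})\,d\mu$ at both endpoints. It is then affine, and the bodies are translates by Corollary \ref{convexset}.

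For existence we use Alexandrov's variational method, which was applied to a related problem for valuations in \cite{DX}. On the set $\{P>0\}$, consider the translation invariant function
$$
G(K)=\log P(K)-\int h_K\,d\mu .
$$
By the assumptions on $\mu$, the integral is at least a positive constant times the diameter of $K$. Since $P(K)\leq|K|$, Blaschke's theorem shows that $G$ attains its maximum at some body $L$. Passing to a subbody does not increase the integral, so $L$ is stable.

Let $f=h_M-h_K$. For small $t>0$, let $L_t$ be the largest convex body with $h_{L_t}\leq h_L+tf$. Then $L_t\to L$, and Alexandrov's lemma (\cite[Section 7.5]{Schneider}) gives
$$
|L_t|=|L|+t\int f\,dS_{n-1}(L)+o(t).
$$
Moreover $L_t+tK\subseteq L+tM$. By the monotonicity, polynomiality and continuity of $\theta$,
$$
\theta(L_t)+t\,\theta_L(K)\leq\theta(L)+t\,\theta_L(M)+o(t).
$$
Hence $P(L_t)\geq P(L)+t\int f\,d\mu_L+o(t)$, and
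$$
0\geq G(L_t)-G(L)\geq t\Big(\frac{1}{P(L)}\int f\,d\mu_L-\int f\,d\mu\Big)+o(t).
$$
This holds for both $f$ and $-f$, so $\mu_L=P(L)\mu$.
\end{proof}

\subsection{An open problem}
In all our results the positive term of $P$ is the volume. This is used in Proposition \ref{existence}, where the solution of the Monge-Amp\`ere equation is automatically convex. We do not know if the first inequality of Corollary \ref{ratio} holds for the quotients $V_k/V_{k-1}$ of intrinsic volumes with $2<k<n$. These are the remaining cases of the relaxed form of Milman's question.

\begin{thebibliography}{99}

\bibitem{AOG} D. Abdolazimi and S. Oveis Gharan, \emph{Complete log concavity of coverage-like functions}, arXiv:2303.03741.

\bibitem{ADM} S. Alesker, S. Dar and V. Milman, \emph{A remarkable measure preserving diffeomorphism between two convex bodies in $\R^n$}, Geom. Dedicata 74 (1999).

\bibitem{ACC} F. Alter, V. Caselles and A. Chambolle, \emph{A characterization of convex calibrable sets in $\R^N$}, Math. Ann. 332 (2005).

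\bibitem{Berndtsson} B. Berndtsson, \emph{Superforms, supercurrents and convex geometry}, arXiv preprint, January 2025.

\bibitem{BF} A. Bernig and J. H. G. Fu, \emph{Hermitian integral geometry}, Ann. of Math. 173 (2011).

\bibitem{BH} P. Br\"and\'en and J. Huh, \emph{Lorentzian polynomials}, Ann. of Math. 192 (2020).

\bibitem{BOM} L. Brauner and O. Ortega-Moreno, \emph{Hyperbolicity beyond convexity in the Alexandrov-Fenchel inequality}, arXiv:2610.08746.

\bibitem{Brenier} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. 44 (1991).

\bibitem{CCS} A. Colesanti, P. Cuoghi and P. Salani, \emph{Brunn-Minkowski inequalities for two functionals involving the $p$-Laplace operator}, Appl. Anal. 85 (2006).

\bibitem{Collins} T. C. Collins, \emph{Concave elliptic equations and generalized Khovanskii-Teissier inequalities}, Pure Appl. Math. Q. 17 (2021).

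\bibitem{CS} T. C. Collins and G. Sz\'ekelyhidi, \emph{Convergence of the $J$-flow on toric manifolds}, J. Differential Geom. 107 (2017).

\bibitem{DX} N.-B. Dang and J. Xiao, \emph{Positivity of valuations on convex bodies and invariant valuations by linear actions}, J. Geom. Anal. 31 (2021).

\bibitem{DMS} V. Datar, R. Mete and J. Song, \emph{Minimal slopes and bubbling for complex Hessian equations}, arXiv:2312.03370.

\bibitem{DCT} A. Dembo, T. M. Cover and J. A. Thomas, \emph{Information theoretic inequalities}, IEEE Trans. Inform. Theory 37 (1991).

\bibitem{FM1} H. Fang and B. Ma, \emph{On a fully nonlinear elliptic equation with differential forms}, arXiv:2309.15451.

\bibitem{FM2} H. Fang and B. Ma, \emph{Ideal G{\aa}rding polynomials}, arXiv:2607.16832.

\bibitem{FGM} M. Fradelizi, A. Giannopoulos and M. Meyer, \emph{Some inequalities about mixed volumes}, Israel J. Math. 135 (2003).

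\bibitem{Giusti} E. Giusti, \emph{On the equation of surfaces of prescribed mean curvature. Existence and uniqueness without boundary conditions}, Invent. Math. 46 (1978).

\bibitem{Gromov} M. Gromov, \emph{Convex sets and K\"ahler manifolds}, in: Advances in differential geometry and topology, World Scientific, 1990.

\bibitem{Lagerberg} A. Lagerberg, \emph{Super currents and tropical geometry}, Math. Z. 270 (2012).

\bibitem{LS} M. Lejmi and G. Sz\'ekelyhidi, \emph{The $J$-flow and stability}, Adv. Math. 274 (2015).

\bibitem{Liu} J. Liu, \emph{The $J$-equation at the birational minimal slope}, arXiv:2609.28411.

\bibitem{McCann} R. J. McCann, \emph{Existence and uniqueness of monotone measure-preserving maps}, Duke Math. J. 80 (1995).

\bibitem{McMullen} P. McMullen, \emph{Valuations and Euler-type relations on certain classes of convex polytopes}, Proc. London Math. Soc. 35 (1977).

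\bibitem{Schneider} R. Schneider, \emph{Convex bodies: the Brunn-Minkowski theory}, second edition, Cambridge University Press, 2014.

\bibitem{SvH} Y. Shenfeld and R. van Handel, \emph{Mixed volumes and the Bochner method}, Proc. Amer. Math. Soc. 147 (2019).

\end{thebibliography}

\end{document}
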